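\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\def\divider#1{\medskip\noindent$\bullet\quad${\bf #1}\par\smallskip}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title[Long-time smoothing on rough manifolds]{Long-time local smoothing for the Schr\"odinger equation on rough manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global-in-time local smoothing estimate, with endpoint weights, for the Schr\"odinger equation on non-trapping asymptotically conic manifolds of dimension $n\geq 3$. The metric need only be $C^1$, and need only approach the cone at a Dini rate. Rodnianski and Tao proved such an estimate for smooth compact perturbations of $\R^3$, and its later extensions to general non-trapping metrics use at least two derivatives. Both of our hypotheses are sharp. There is a non-trapping compact perturbation of $\R^n$, everywhere differentiable with bounded derivative, for which there is no local smoothing of any order. Also, the global estimate can fail at every monotone decay rate which is not Dini. For Lipschitz metrics we show that the global-in-time estimate is nevertheless equivalent to the local-in-time one.
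\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth connected manifold of dimension $n\geq 3$, without boundary. We suppose that $M$ carries a smooth proper function $r:M\to[1,\infty)$ and an identification of $\{r\geq 2\}$ with $[2,\infty)_r\times Y$, where $(Y,g_Y)$ is a non-empty smooth closed Riemannian manifold. Let $g_0:=dr^2+r^2g_Y$ be the conic metric and $\nabla^0$ its connection. A locally Lipschitz metric $g$ on $M$ will be called \emph{asymptotically conic} if
\begin{equation}\label{decay}
|g-g_0|_{g_0}+r|\nabla^0 g|_{g_0}\leq \eps(r)\qquad\text{a.e. on }\{r\geq 2\}
\end{equation}
for some bounded measurable function $\eps$ with
\begin{equation}\label{dini}
\lim_{r\to\infty}\eps(r)=0,\qquad \int_2^\infty \eps(r)\,\frac{dr}{r}<\infty .
\end{equation}
The basic example is $M=\R^n$ with $g_0$ Euclidean and $r=|x|$ for $|x|\geq 2$. Rates as slow as $\eps(r)=(\log r)^{-2}$ are allowed.

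Let $H:=-\Delta_g$ be the non-negative self-adjoint operator on $L^2(M,dg)$ associated with the form $\int_M|\nabla u|^2\,dg$. We study the solutions $e^{-itH}u_0$ of the Schr\"odinger equation $u_t=-iHu$. We write
$$\|u\|_{\dot H^s}:=\|H^{s/2}u\|_{L^2},\qquad \|u\|_{H^s}:=\|(1+H)^{s/2}u\|_{L^2},\qquad M_R:=\{r\leq R\}.$$
When $g$ is $C^1$, the Hamilton vector field of $p(x,\xi):=\frac12|\xi|_g^2$ is continuous. The projections of its integral curves are the geodesics; they exist, but need not be determined by their initial data. We call $g$ \emph{non-trapping} if no unit speed geodesic $\R\to M$ is contained in a compact set.

We first describe what is known about the estimate
\begin{equation}\label{weighted}
\int_\R \|r^{-1/2-\sigma}\nabla e^{-itH}u_0\|_{L^2}^2+\|r^{-3/2-\sigma}e^{-itH}u_0\|_{L^2}^2\ dt\leq C_\sigma\|u_0\|_{\dot H^{1/2}}^2,\qquad \sigma>0.
\end{equation}
Local smoothing in Euclidean space goes back to \cite{constantin}, \cite{sjolin}, \cite{vega}. For smooth metrics and bounded time intervals it is equivalent to non-trapping \cite{cks}, \cite{doi}. Rodnianski and Tao \cite{rt} proved \eqref{weighted} for smooth non-trapping compact perturbations of $\R^3$. They later treated smooth asymptotically conic manifolds in \cite{rt2}; see also \cite{br} for sharp low energy bounds in that setting. The weakest hypotheses we know of for general non-trapping metrics are those of Marzuola, Metcalfe and Tataru \cite{mmt}. They obtain an endpoint form of the estimate on $\R^n$ for operators whose principal coefficients obey
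\begin{equation}\label{mmt}
\sum_{j\geq 0}\ \sup_{2^j\leq r\leq 2^{j+1}}\big(r^2|\partial^2 g|+r|\partial g|+|g-I|\big)<\infty.
\end{equation}
(They also allow lower order and forcing terms, which we do not consider.) At high energy, non-trapping resolvent bounds for $C^{1,1}$ metrics with Euclidean ends are proved in \cite{gsw}, where the case of non-unique geodesics is raised as a question. On compact manifolds, Burq, Dehman and Le Rousseau \cite{bdl} showed that the geometric control condition implies observability of waves for $C^1$ metrics and for their small Lipschitz perturbations.

Our main result removes the second derivative from \eqref{mmt} altogether, both locally and at infinity.

\begin{theorem}\label{main}
Let $g$ be an asymptotically conic metric on $M$ which is $C^1$ and non-trapping. Then for all $u_0\in H^1(M)$,
\begin{equation}\label{global}
\sup_{R\geq 1}\int_\R\int_{M_R}\frac{|\nabla e^{-itH}u_0|^2}{R}+\frac{|e^{-itH}u_0|^2}{R^3}\ dg\,dt\leq C\|u_0\|_{\dot H^{1/2}}^2 .
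\end{equation}
\end{theorem}

Summing over dyadic $R$ gives \eqref{weighted} for every $\sigma>0$, so this contains the main theorem of \cite{rt}. The passage from short to long times needs even less regularity.

\begin{theorem}\label{equiv}
Let $g$ be a locally Lipschitz asymptotically conic metric. The following are equivalent.
\begin{itemize}
\item[(a)] The estimate \eqref{global} holds.
\item[(b)] For each compact $K\subset M$ there is $C_K$ such that $\int_0^1\|\nabla e^{-itH}u_0\|_{L^2(K)}^2\,dt\leq C_K\|u_0\|_{H^{1/2}}^2$ for all $u_0\in H^1(M)$.
\item[(c)] For each compact $K\subset M$ there is $C_K$ such that $\lambda\|u\|_{L^2}\leq C_K\|(H-\lambda^2)u\|_{L^2}$ for all $\lambda\geq C_K$ and all $u\in D(H)$ supported in $K$.
\end{itemize}
\end{theorem}

In view of this, one might expect Theorem \ref{main} to hold for Lipschitz metrics, given a strong enough notion of non-trapping. The concentration examples of Castro and Zuazua \cite{cz} do not exclude this, since their coefficients are not Lipschitz. It is nevertheless false. Below, $\{p,a\}:=\partial_\xi p\cdot\partial_x a-\partial_x p\cdot\partial_\xi a$.

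\begin{theorem}[The regularity is sharp]\label{lip}
For each $n\geq 3$ there is a metric $g$ on $\R^n$, Euclidean outside a compact set $K$ and everywhere differentiable with bounded derivative, with the following properties.
\begin{itemize}
\item[(i)] For each ball $B$ there is $a\in C^\infty(T^*\R^n)$ such that $\{p,a\}(x,\xi)\geq 1$ whenever $x\in B$ and $|\xi|_g=1$.
\item[(ii)] There are non-zero $u_j\in C_c^\infty(\R^n)$, supported in $K$, such that for every $0<\delta\leq 1$
$$\|u_j\|_{H^{1-\delta}}^{-2}\int_0^1\|\nabla e^{-itH}u_j\|_{L^2(K)}^2\,dt\to\infty\qquad\text{as }j\to\infty.$$
\end{itemize}
\end{theorem}

By (i), unit speed geodesics leave each ball within a fixed time. The inequality in (i) persists when $\partial_xp$ is replaced by a convex combination of limits of its nearby values. So the same holds for unit speed solutions of Hamilton's equations in the generalized sense of Filippov.

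\begin{theorem}[The decay is sharp]\label{slow}
Let $n\geq 3$, and let $\eps:[2,\infty)\to(0,\infty)$ be non-increasing with $\int_2^\infty\eps(r)\,dr/r=\infty$. Then there is a smooth non-trapping metric on $\R^n$ obeying \eqref{decay}, with $g_0$ Euclidean, for which
\begin{equation}\label{weak}
\int_\R\|\nabla e^{-itH}u_0\|_{L^2(|x|\leq 1)}^2\,dt\leq C\|u_0\|_{H^1}^2
\end{equation}
fails for every $C$. In particular \eqref{weighted} and \eqref{global} fail.
\end{theorem}

Our constants come from compactness arguments and are not effective. We also do not claim that non-trapping is necessary for \eqref{global} when $g$ is merely $C^1$; the exact criterion we obtain is (c).

Here is an informal account of the proofs. As in \cite{rt} we treat low, medium and high energies separately, but we work at fixed energy $\lambda^2$, as in \cite{mmt}, \cite{rt2}. The usual Morawetz multiplier has a zeroth order part, and integrating it by parts differentiates the metric more than once. We use only the first order part, and only at distances of many wavelengths from the origin, where zeroth order errors are negligible. This gives a monotonicity formula which involves one derivative of $g$. It belongs to the family of radial energy arguments of Kato \cite{kato59} and Agmon \cite{agmon} (see also \cite{cv}, \cite{rt2}), with a convexified weight of the kind used in \cite[\S 17.2]{hormander}.

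The formula shows that a sequence of functions violating the estimate must become negligible outside a ball. At low and medium energies this contradicts unique continuation. At high energies it produces compactly supported quasimodes, contradicting (c). The region within one wavelength of the origin is recovered afterwards from elliptic estimates. To verify (c) for $C^1$ metrics we use semiclassical measures as in \cite{burq}; this step is an adaptation of the argument of \cite{bdl}.

The example in Theorem \ref{lip} exploits the fact that a Lipschitz metric can oscillate with amplitude $1/\lambda$ at the wavelength $1/\lambda$. Such an oscillation acts as a Bragg grating, which transfers a wave from one family of rays to another; this is familiar from coupled-mode theory in optics \cite{yariv}. We arrange two gratings so that a wave is passed back and forth between families of rays, each of which escapes. The oscillation is placed in the component of the metric normal to a family of cylinders. In this position it acts on waves tangent to the cylinders, through the volume form, but exerts no force on the tangent rays. The example in Theorem \ref{slow} is of von Neumann--Wigner type \cite{vnw}; see \cite{jl} for related constructions on manifolds.

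\section{Notation}

Constants $C,c>0$ may depend on $(M,g)$ and $\eps$, but not on $\lambda$, $R$ or the functions being estimated. We write $\|\cdot\|$ for the norm of $L^2(M)$. Gradients and lengths are taken with respect to $g$. Until Section \ref{lip-sec}, $g$ is locally Lipschitz and asymptotically conic, and given $u$ and $\lambda>0$ we always write
$$f:=(-\Delta_g-\lambda^2)u.$$

We use the following standard facts about Lipschitz metrics. Interior $H^2$ estimates hold, with constants depending only on ellipticity and Lipschitz bounds; in particular $D(H)\subset H^2_{loc}$. If $f=0$ on a connected open set and $u$ vanishes on a non-empty open subset, then $u$ vanishes on the whole set \cite[Theorem 17.2.6]{hormander}. The operator $\cos(t\sqrt H)$ enlarges supports by a distance at most $|t|$. Testing the equation against a cutoff of $\bar u$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
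\|\nabla u\|_{L^2(M_R)}^2\leq C(\lambda^2+R^{-2})\|u\|_{L^2(M_{2R})}^2+C\|f\|_{L^2(M_{2R})}\|u\|_{L^2(M_{2R})},\qquad R\geq 1.
\end{equation}

Since $n\geq 3$, we also have
\begin{equation}\label{hardy}
\|u/r\|+\|u\|_{L^{2n/(n-2)}}\leq C\|\nabla u\|,\qquad u\in H^1(M).
\end{equation}
The first bound follows from the one-dimensional Hardy inequality in $r$ and the Poincar\'e inequality on a compact connected domain containing $M_3$. The second then follows by summing the Sobolev inequalities on dyadic shells. By \cite[\S 2.4]{davies}, \eqref{hardy} implies $\|e^{-tH}\|_{L^2\to L^\infty}\leq Ct^{-n/4}$. Writing $(1+H/\lambda^2)^{-n}$ as an integral of the heat semigroup, we deduce that for Schwartz functions $\psi$
\begin{equation}\label{bernstein}
\|\psi(\sqrt H/\lambda)\|_{L^2\to L^\infty}\leq C_\psi\lambda^{n/2}.
\end{equation}

Put $\nu:=(n-1)/2$. On $\{r>2\}$ define measures $d\sigma_r$ on the level sets of $r$ by $r^{1-n}dg=d\sigma_r\,dr$. Let $\nabla_N$ and $\nabla_T$ be the components of the gradient normal and tangent to these level sets. With $v:=r^\nu u$ we define
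\begin{equation}\label{energies}
\begin{split}
e(r)&:=\int \big(|\nabla_N v|^2+|\nabla_T v|^2+\lambda^2|v|^2\big)\,d\sigma_r,\\
E(r)&:=\int \big(|\nabla_N v|^2-|\nabla_T v|^2+\lambda^2|v|^2\big)\,d\sigma_r,\\
F(r)&:=\int r^{n-1}|f|\,(|\nabla u|+\lambda|u|)\,d\sigma_r .
\end{split}
\end{equation}
We have $r^{-\nu}\nabla v=\nabla u+\nu r^{-1}u\nabla r$. Hence, on any shell where $\lambda r\geq 1$, the integral $\int e\,dr$ is comparable to $\int(|\nabla u|^2+\lambda^2|u|^2)\,dg$.

\section{Overview of proof}\label{overview-sec}

In this section we reduce Theorems \ref{main} and \ref{equiv} to a series of propositions. The first is the only place where the integrability in \eqref{dini} is used. Its proof is deferred to Section \ref{mono-sec}.

\begin{proposition}[Monotonicity formula]\label{mono}
Let $L$ be sufficiently large. Let $\lambda>0$, put
$$\rho=\rho(\lambda):=L\max(1,1/\lambda),$$
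and let $u\in H^2_{loc}(\{r>\rho\})$. Then $E$ is locally absolutely continuous on $(\rho,\infty)$, and there is a locally Lipschitz $W:(\rho,\infty)\to[1,2]$ such that
\begin{equation}\label{mono-eq}
(WE)'\geq -CF,\qquad (rE)'\geq \tfrac12 e-CrF\qquad\text{a.e.}
\end{equation}
Moreover, if $f=0$ and $E\leq 0$ for all $r>\rho$, then $u=0$ for $r>\rho$.
\end{proposition}

This proposition concerns only the end of $M$, so it also applies to $g_0$. We fix $L\geq 2+\sup|\nabla r|$ for which it holds for both $g$ and $g_0$. Note that $\lambda\rho\geq 1$. In Section \ref{local-sec} we deduce

\begin{proposition}[Localization]\label{local}
Let $\lambda>0$, $u\in D(H)$ and $N:=\|f\|(\|\nabla u\|+\lambda\|u\|)$. Then
\begin{align}
E(r)&\leq CN&&\text{for }r>\rho,\label{flux}\\
\int_{2\rho\leq r\leq R}|\nabla u|^2+\lambda^2|u|^2\ dg&\leq CRN+C\lambda\rho^{-1}\|u\|_{L^2(M_{4\rho})}^2&&\text{for }R\geq 2\rho,\label{exterior}\\
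\int_{M_R}|\nabla u|^2+\lambda^2|u|^2\ dg&\leq CRN+C\lambda^2\|u\|_{L^2(M_{4\rho})}^2&&\text{for }R\geq \rho.\label{ball}
\end{align}
\end{proposition}

What is left to control is the mass in $M_{4\rho}$. The estimate we need is
\begin{equation}\label{key}
\|u\|_{L^2(M_{4\rho})}^2\leq C\,\frac{\rho}{\lambda}\,\|(H-\lambda^2)u\|\,\|u\|\qquad\text{for all }u\in D(H).
\end{equation}
It is established in three ranges, in Sections \ref{low-sec}, \ref{med-sec} and \ref{high-sec} respectively.

\begin{proposition}[Low energy estimate]\label{low}
There is $\lambda_0>0$ such that \eqref{key} holds uniformly for $0<\lambda\leq\lambda_0$.
\end{proposition}

\begin{proposition}[Medium energy estimate]\label{med}
The estimate \eqref{key} holds uniformly for $\lambda$ in any compact subset of $(0,\infty)$.
\end{proposition}

\begin{proposition}[High energy estimate]\label{high}
If condition {\rm (c)} of Theorem \ref{equiv} holds, then \eqref{key} holds uniformly for all sufficiently large $\lambda$. Condition {\rm (c)} holds if {\rm (b)} does, and also if $g$ is $C^1$ and non-trapping.
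\end{proposition}

Clearly (a) implies (b). So both theorems follow once we show that \eqref{key}, for all $\lambda>0$, implies \eqref{global}. We do this now.

Fix $R\geq 1$ and let $Tu:=R^{-1/2}1_{M_R}\cdot(\nabla u,u/R)$. For $0<\delta\leq\lambda^2$ let $\Pi:=1_{[\lambda^2,\lambda^2+\delta]}(H)$. We claim that
\begin{equation}\label{cluster}
\|T\Pi\|_{L^2\to L^2}^2\leq C\lambda\delta .
\end{equation}
Let $u$ lie in the range of $\Pi$. Then $\|f\|\leq\delta\|u\|$ and $N\leq C\lambda\delta\|u\|^2$, and \eqref{key} gives
\begin{equation}\label{cluster0}
\|u\|_{L^2(M_{4\rho})}^2\leq C\rho\lambda^{-1}\delta\|u\|^2 .
\end{equation}
If $R\geq\max(1,1/\lambda)$, then $R^{-2}\leq\lambda^2$, and \eqref{cluster} follows from \eqref{ball} at radius $LR\geq\rho$.

Suppose instead that $1\leq R<1/\lambda$, so that $\rho=L/\lambda$. Let $\psi(s):=\int\cos(ts)\psi_0(t)\,dt$, where $\psi_0\geq 0$ is smooth, supported in $[-\frac12,\frac12]$ and of integral one. Then $\psi\geq\frac12$ on $[0,2]$. Hence $u=\psi(\sqrt H/\lambda)\tilde u$ with $\tilde u$ in the range of $\Pi$ and $\|\tilde u\|\leq 2\|u\|$. By finite speed of propagation, the values of $u$ on $M_\rho$ depend only on those of $\tilde u$ on $M_{4\rho}$. From \eqref{bernstein} and \eqref{cluster0} we get $\|u\|_{L^\infty(M_\rho)}^2\leq C\lambda^{n-2}\delta\|u\|^2$. Since $2R\leq\rho$, $n\geq 3$ and $\lambda R\leq 1$, this gives
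$$\|u\|_{L^2(M_{2R})}^2\leq CR^n\lambda^{n-2}\delta\|u\|^2\leq CR^3\lambda\delta\|u\|^2 .$$
The same bound applies to $R^2f$, which lies in the range of $\Pi$ and has norm at most $\|u\|$. Inserting both bounds into \eqref{cacc} yields $\|\nabla u\|_{L^2(M_R)}^2\leq CR\lambda\delta\|u\|^2$. This proves \eqref{cluster}.

Kato's criterion \cite[Theorem 5.1]{kato66} states that for a bounded operator $A$,
$$\int_\R\|Ae^{-itH}w\|^2\,dt\leq 2\pi\,\sup_I\frac{\|A1_I(H)\|^2}{|I|}\ \|w\|^2,$$
where $I$ ranges over bounded intervals. Take $A=TH^{-1/4}1_{[1/k,k]}(H)$. The quantity $\|A1_I(H)\|^2=\|A1_I(H)A^*\|$ is subadditive in $I$. Cutting $I$ into short intervals and using \eqref{cluster}, we see that it is at most $C|I|$, uniformly in $k$ and $R$. We now take $w=H^{1/4}u_0$ and let $k\to\infty$. Since $H$ has no kernel by \eqref{hardy}, Fatou's lemma gives \eqref{global}.

The three energy estimates are proved by contradiction, and we record the common first step. If \eqref{key} fails to hold uniformly in some range of $\lambda$, there are $\lambda_k$ in that range and $u_k\in D(H)$ such that, with $\rho_k:=\rho(\lambda_k)$,
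$$\|u_k\|_{L^2(M_{4\rho_k})}=1,\qquad \|f_k\|\,\|u_k\|=o(\lambda_k/\rho_k).$$
We call this a \emph{bad sequence}. As $\|u_k\|\geq 1$ and $\|\nabla u_k\|^2\leq\lambda_k^2\|u_k\|^2+\|f_k\|\|u_k\|$, a bad sequence obeys
\begin{equation}\label{bad}
\|f_k\|=o(\lambda_k/\rho_k),\qquad N_k=o(\lambda_k^2/\rho_k).
\end{equation}

\section{Physical space localization}\label{local-sec}

Here we prove Proposition \ref{local}. We have $\int_\rho^\infty F\,dr\leq N$. Also $|E|\leq e$, and $e$ is integrable because $u\in H^1(M)$. So $E\to0$ along some sequence of radii tending to infinity. Integrating the first inequality of \eqref{mono-eq} from $r$ up to these radii gives \eqref{flux}.

Next we bound $E$ from below at one radius. Since $\|f\|\|u\|\leq N/\lambda\leq\rho N$, the inequality \eqref{cacc} gives
\begin{equation}\label{inner}
\int_{M_{2\rho}}|\nabla u|^2+\lambda^2|u|^2\ dg\leq C\rho N+C\lambda^2\|u\|_{L^2(M_{4\rho})}^2 .
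\end{equation}
Let $\chi\in C_c^\infty((\rho,2\rho))$ satisfy $0\leq\chi\leq 1$, $|\chi'|\leq C/\rho$ and $\int\chi\geq\rho/2$. Then
$$\int_M\chi(r)(|\nabla u|^2-\lambda^2|u|^2)\,dg=\Re\int_M\big(\chi f\bar u-\bar u\,\nabla\chi\cdot\nabla u\big)\,dg .$$
As $-E\leq\int(|\nabla v|^2-\lambda^2|v|^2)\,d\sigma_r$, it follows that
\begin{align*}
-\int\chi E\,dr&\leq\|f\|\|u\|+C\int_{M_{2\rho}}\rho^{-1}|u||\nabla u|+\rho^{-2}|u|^2\ dg\\
&\leq \rho N+\frac{C}{\lambda\rho}\int_{M_{2\rho}}|\nabla u|^2+\lambda^2|u|^2\ dg .
\end{align*}
By \eqref{inner} there is therefore $r_0\in(\rho,2\rho)$ with
$$-r_0E(r_0)\leq C\rho N+C\lambda\rho^{-1}\|u\|_{L^2(M_{4\rho})}^2.$$
The second inequality of \eqref{mono-eq} gives
$$\frac12\int_{r_0}^Re\,dr\leq RE(R)-r_0E(r_0)+CRN.$$
Together with \eqref{flux} this proves \eqref{exterior}. Adding \eqref{inner} gives \eqref{ball}.

\section{Low energy estimate}\label{low-sec}

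Suppose Proposition \ref{low} is false. Then there is a bad sequence with $\lambda_k\to0$. We may assume $\rho_k=L/\lambda_k$, so that $\|f_k\|=o(\lambda_k^2)$ and $N_k=o(\lambda_k^3)$. By \eqref{ball}, for each fixed $S\geq L$,
\begin{equation}\label{lowbound}
\int_{M_{S/\lambda_k}}\lambda_k^{-2}|\nabla u_k|^2+|u_k|^2\ dg\leq C_S .
\end{equation}
Multiply $u_k$ by a cutoff at scale $\rho_k$ which equals $1$ on $M_{\rho_k}$, and apply \eqref{hardy} and \eqref{lowbound}. This gives $\|u_k/r\|_{L^2(M_{\rho_k})}\leq C\lambda_k$, and hence $\|u_k\|_{L^2(M_{\eta/\lambda_k})}\leq C\eta$ for $0<\eta<1$. Fixing $\eta$ small, we have
\begin{equation}\label{notip}
\|u_k\|_{L^2(\eta\leq\lambda_kr\leq 4L)}\geq\tfrac12 .
\end{equation}

We now rescale to the cone $(0,\infty)\times Y$. For $r>2\lambda_k$ put
$$\Theta_k(r,\omega):=(r/\lambda_k,\omega),\qquad g_k:=\lambda_k^2\Theta_k^*g,\qquad U_k:=\lambda_k^{-n/2}u_k\circ\Theta_k.$$
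This change preserves $L^2$ norms. By \eqref{decay} and \eqref{dini}, $g_k\to g_0$ in the Lipschitz norm on compact subsets of the cone. Also $(\Delta_{g_k}+1)U_k\to0$ in $L^2$, and $U_k$ is bounded in $H^1_{loc}$ by \eqref{lowbound}. So $U_k$ is bounded in $H^2_{loc}$, and a subsequence converges in $H^1_{loc}$ to a solution $U$ of $(\Delta_{g_0}+1)U=0$. By \eqref{notip}, $U\neq0$.

Let $E_k$ be the function $E$ of \eqref{energies} for $(g,\lambda_k,u_k)$. The corresponding function for $(g_k,1,U_k)$ is $\lambda_k^{-3}E_k(r/\lambda_k)$. By \eqref{flux}, this is at most $C\lambda_k^{-3}N_k=o(1)$ for $r>L$. It converges in $L^1_{loc}$ to the function $E$ for $(g_0,1,U)$, which is therefore non-positive for $r>L$. By Proposition \ref{mono}, $U=0$ for $r>L$. Unique continuation on each component of the cone gives $U=0$, a contradiction.

\section{High energy estimate}\label{high-sec}

We prove the three assertions of Proposition \ref{high} in turn.

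\divider{Condition (c) implies \eqref{key} for large $\lambda$.}

Otherwise there is a bad sequence with $\lambda_k\to\infty$ and $\rho_k=L$. By \eqref{exterior} and \eqref{bad},
$$\int_{2L\leq r\leq 4L}|\nabla u_k|^2+\lambda_k^2|u_k|^2\ dg=o(\lambda_k^2).$$
Let $\chi$ be smooth, supported in $M_{4L}$ and equal to $1$ on $M_{2L}$. Then $\|\chi u_k\|\to1$, while
$$(H-\lambda_k^2)(\chi u_k)=\chi f_k-2\nabla\chi\cdot\nabla u_k-(\Delta_g\chi)u_k$$
is $o(\lambda_k)$ in $L^2$. This contradicts (c).

\divider{Condition (b) implies (c).}

We use the following lemma, which will be needed again in Section \ref{lip-sec}.

\begin{lemma}\label{quasi}
Let $u\in D(H)$ be supported in a compact set $K$, with $\|u\|=1$ and $\|(H-\lambda^2)u\|\leq\eta$, where $1\leq\eta\leq\lambda^2/4$. Then $\|u\|_{H^s}\leq(2\lambda)^s$ for $0\leq s\leq1$, and
$$\int_0^1\|\nabla e^{-itH}u\|_{L^2(K)}^2\,dt\geq\frac{\lambda^2}{128\,\eta}.$$
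\end{lemma}

\begin{proof}
We have $\|u\|_{H^1}^2\leq1+\lambda^2+\eta\leq4\lambda^2$, and the first claim follows by interpolation. For $0\leq t\leq1/(2\eta)$ we have $\|e^{-itH}u-e^{-it\lambda^2}u\|\leq\frac12$. Hence
$$2\lambda\|\nabla e^{-itH}u\|_{L^2(K)}\geq|\langle\nabla e^{-itH}u,\nabla u\rangle|=|\langle e^{-itH}u,Hu\rangle|\geq\frac{\lambda^2}2-\eta\geq\frac{\lambda^2}4 .$$
Squaring and integrating over these $t$ gives the second claim.
\end{proof}

If (c) fails, the lemma applies with $K$ fixed, $\lambda\to\infty$ and $\eta=o(\lambda)$. Then $\lambda^2/\eta$ is not $O(\lambda)$, so (b) fails.

\divider{Non-trapping $C^1$ metrics obey (c).}

Suppose not. Then there are $h=h_k\to0$ and $u=u_k$, supported in a fixed compact set $K$, with $\|u\|=1$ and $\|(h^2H-1)u\|=o(h)$. In particular $h\nabla u$ is bounded in $L^2$. After passing to a subsequence, $u_k$ has a semiclassical measure $\mu$ on $T^*M$ (see \cite[Chapters 5 and 14]{zworski}).\footnote{One takes the usual measure relative to a smooth density, and multiplies it by the continuous ratio of $dg$ to that density.} It is supported over $K$. It has total mass $1$, since the bound on $h\nabla u$ prevents loss of mass as $|\xi|\to\infty$.

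Work in a chart, where $dg=J\,dx$, and use the inner product of $L^2(dx)$ and $D:=-i\partial$. Let $\chi,\tilde\chi$ be smooth and compactly supported in the chart, with $\tilde\chi=1$ near $\supp\chi$, and put $w:=\tilde\chi u$. For $b\in C_c^\infty(\R^n)$, $|\alpha|\leq1$, and continuous $c$ supported in $\supp\chi$, we have
\begin{equation}\label{measure}
\langle c\,b(hD)w,(hD)^\alpha w\rangle\to\int c(x)b(\xi)\xi^\alpha J^{-1}\,d\mu .
\end{equation}
For smooth $c$ this follows from the definition of $\mu$ and an integration by parts. The general case follows by uniform approximation.

If $c\in C^1_c(\R^n)$, then in operator norm on $L^2$
\begin{equation}\label{comm}
\frac ih[c,b(hD)]=-\partial c\cdot(\partial b)(hD)+o(1).
\end{equation}
Indeed, the left side has kernel $ih^{-1}(c(x)-c(y))\,h^{-n}\check b((x-y)/h)$. Replacing $c(x)-c(y)$ by $\partial c(x)\cdot(x-y)$ gives the main term. By Schur's test the error has norm at most $\int\omega(h|z|)|z||\check b(z)|\,dz=o(1)$, where $\omega$ is the modulus of continuity of $\partial c$.

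Let $G^{jl}:=Jg^{jl}$ and $P:=hD_jG^{jl}hD_l-J$, with summation over repeated indices. Thus $P=J(h^2H-1)$ in the chart. We cut off $G^{jl}$ and $J$ away from $\supp\tilde\chi$ so that they lie in $C_c^1(\R^n)$. Put $B:=\chi\,b(hD)$. The function $Pw$ is the sum of a term which is $o(h)$ in $L^2$ and of $[P,\tilde\chi]u$. The latter is $O(h)$ in $L^2$ and is supported at a positive distance from $\supp\chi$. Since $\check b$ decays rapidly,
\begin{equation}\label{small}
\langle Bw,Pw\rangle=o(h),\qquad\langle BPw,w\rangle=o(h).
\end{equation}
Let $\tilde p:=J(|\xi|_g^2-1)$. The first relation in \eqref{small} and \eqref{measure} give $\int\chi b\,\tilde pJ^{-1}d\mu=0$. So $\mu$ is supported in $\{|\xi|_g=1\}$. Next,
\begin{align*}
\frac ih[P,B]={}&(\partial_j\chi)\,b(hD)G^{jl}hD_l+hD_jG^{jl}(\partial_l\chi)\,b(hD)\\
&+hD_j\,\chi\,\frac ih[G^{jl},b(hD)]\,hD_l-\chi\,\frac ih[J,b(hD)].
\end{align*}
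We apply this to $w$, pair with $w$, and move each leading $hD_j$ to the second factor. Using \eqref{comm}, \eqref{measure} and \eqref{small} we obtain
$$0=\int\{\tilde p,\chi b\}J^{-1}\,d\mu=2\int\{p,\chi b\}\,d\mu .$$
Any test function supported over the chart is a $C^1$ limit of linear combinations of products $\chi(x)b(\xi)$. By a partition of unity, $\int\{p,a\}\,d\mu=0$ for all $a\in C_c^\infty(T^*M)$.

We now use a result of Burq, Dehman and Le Rousseau. As they point out, it also follows from the superposition principle of Ambrosio and Crippa.

\begin{theorem}[\cite{bdl}]
Let $Z$ be a continuous vector field on a smooth manifold, and let $\mu\geq0$ be a Radon measure with $\int Za\,d\mu=0$ for all $a\in C_c^\infty$. Then $\supp\mu$ is a union of maximally extended integral curves of $Z$.
\end{theorem}

In our case $\supp\mu$ is compact and non-empty, so it contains an integral curve defined on all of $\R$. Its projection is a unit speed geodesic contained in $K$. This contradiction completes the proof of Proposition \ref{high}.

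\section{Medium energy estimate}\label{med-sec}

Suppose Proposition \ref{med} is false. Then there is a bad sequence with $\lambda_k\to\lambda\in(0,\infty)$, and so $\rho_k\to\rho(\lambda)$, $\|f_k\|\to0$ and $N_k\to0$. By \eqref{ball} the sequence $u_k$ is bounded in $H^1_{loc}(M)$, and hence in $H^2_{loc}(M)$. A subsequence converges in $H^1_{loc}$ to a function $u$ with
$$(\Delta_g+\lambda^2)u=0,\qquad\|u\|_{L^2(M_{4\rho})}=1.$$
The functions $E$ associated with $u_k$ converge in $L^1_{loc}$ to the one associated with $u$. By \eqref{flux}, the limit is non-positive on $(\rho,\infty)$. Proposition \ref{mono} shows that $u=0$ for $r>\rho$. Since $M$ is connected, unique continuation gives $u=0$, a contradiction.

\section{Proof of the monotonicity formula}\label{mono-sec}

To finish the proofs of Theorems \ref{main} and \ref{equiv} we must establish Proposition \ref{mono}. We work where $r$ is large, and pointwise identities are understood almost everywhere.

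\divider{The radial vector field.}

Let $a:=|\nabla r|^2$ and $X:=a^{-1}\nabla r$, so that $Xr=1$ and $|\nabla_Nv|^2=a|Xv|^2$. By \eqref{decay},
$$|a-1|+r|\nabla a|+|X-\partial_r|+r|\nabla^0(X-\partial_r)|\leq C\eps(r).$$
Write the Lie derivative of $g$ as $\mathcal L_Xg=\mathcal L_{\partial_r}g_0+\mathcal L_{\partial_r}(g-g_0)+\mathcal L_{X-\partial_r}g$. The first term is $\frac2r(g_0-dr^2)$, and the other two are $O(\eps/r)$. Hence
\begin{equation}\label{lie}
(\mathcal L_Xg)(\nabla v,\nabla\bar v)=\frac2r|\nabla_Tv|^2+O(\eps/r)|\nabla v|^2,\qquad\dv X=\frac{2\nu}r+O(\eps/r).
\end{equation}
It follows that $\Delta_gr=\dv(aX)=2\nu a/r+O(\eps/r)$. Define
$$\dv_*Z:=r^{n-1}\dv(r^{1-n}Z),\qquad\Delta_*:=\dv_*\nabla=\Delta_g-\frac{2\nu}r\nabla r\cdot\nabla.$$
Then $\dv_*X=O(\eps/r)$. For any $W^{1,1}_{loc}$ vector field $Z$, the flux $\int Zr\,d\sigma_r$ is locally absolutely continuous in $r$, with derivative $\int\dv_*Z\,d\sigma_r$. For $v\in H^2_{loc}$, the product rule gives Rellich's identity
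\begin{equation}\label{rellich}
\dv_*\big(2\Re((X\bar v)\nabla v)-|\nabla v|^2X\big)=2\Re(X\bar v\,\Delta_*v)+(\mathcal L_Xg)(\nabla v,\nabla\bar v)-(\dv_*X)|\nabla v|^2 .
\end{equation}
Only first derivatives of $g$ and $X$ occur in it.

\divider{The weighted energy.}

Put $\eps_\lambda(r):=\eps(r)+1/(\lambda r)$. For a constant $C_0$ to be chosen, let
$$\kappa:=C_0\eps_\lambda,\qquad W(r):=\exp\int_\rho^r\kappa(s)\,\frac{ds}s .$$
By \eqref{dini}, if $L$ is large in terms of $C_0$, then $\kappa\leq\frac12$ and $1\leq W\leq2$ on $(\rho,\infty)$ for every $\lambda$. For $\tau\geq0$ define $\phi$ by $\phi(\rho)=0$ and $\phi'=\tau W/r$. Then $r\phi''=-(1-\kappa)\phi'$, and in particular $|\phi''|\leq\phi'/r$. The implied constants in this step are independent of $C_0$, $\tau$ and $\lambda$.

Let $v:=e^\phi r^\nu u$ and $\tilde f:=e^\phi r^\nu f$, and set
\begin{gather*}
P:=\int|\nabla_Nv|^2d\sigma_r,\qquad A:=\int|\nabla_Tv|^2d\sigma_r,\qquad B:=\lambda^2\int|v|^2d\sigma_r,\qquad Q:=(\phi')^2\int a|v|^2d\sigma_r,\\
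E_\tau:=P-A+B+Q,\qquad e_\tau:=P+A+B+Q .
\end{gather*}
Thus $E_0=E$ and $e_0=e$. With $\Phi:=\phi+\nu\log r$ we have
$$e^\Phi\Delta_gu=\Delta_*v-2\phi'aXv+(|\nabla\Phi|^2-\Delta_g\Phi)v,$$
and the formula for $\Delta_gr$ gives $|\nabla\Phi|^2-\Delta_g\Phi=a(\phi')^2+O(\phi'/r+r^{-2})$. Therefore
\begin{equation}\label{conj}
\Delta_*v=-\tilde f+2\phi'aXv-(\lambda^2+a(\phi')^2)v+bv,\qquad|b|\leq C(\phi'/r+r^{-2}).
\end{equation}
The flux of the vector field in \eqref{rellich} is $P-A$, and the flux of $(\lambda^2+a(\phi')^2)|v|^2X$ is $B+Q$. So $E_\tau$ is locally absolutely continuous. By \eqref{lie} and the bound on $\nabla a$,
\begin{align*}
(P-A)'&=2\Re\int\Delta_*v\,X\bar v\,d\sigma_r+\frac2rA+O(\eps/r)(P+A),\\
(B+Q)'&=2\Re\int(\lambda^2+a(\phi')^2)\,v\,X\bar v\,d\sigma_r-\frac2r(1-\kappa)Q+O(\eps/r)(B+Q).
\end{align*}
Adding these and using \eqref{conj}, we find
$$E_\tau'=4\phi'P+\frac2rA-\frac2r(1-\kappa)Q+2\Re\int(bv-\tilde f)X\bar v\,d\sigma_r+O(\eps/r)e_\tau .$$
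By the Cauchy--Schwarz inequality and $2\lambda\phi'\leq\lambda^2+(\phi')^2$,
$$2\int|bv||Xv|\,d\sigma_r\leq\phi'P+\frac C{r^2}\int\big(\phi'|v|^2+|v||Xv|\big)\,d\sigma_r\leq\phi'P+\frac{C}{\lambda r^2}\,e_\tau .$$
The term $\phi'P$ is absorbed by $4\phi'P$, and the remaining errors are at most $C\eps_\lambda e_\tau/r$. We take $C_0$ to be this last constant $C$, and conclude that
\begin{equation}\label{master}
rE_\tau'\geq2A-2(1-\kappa)Q-\kappa e_\tau-2r\int|\tilde f||Xv|\,d\sigma_r .
\end{equation}

\divider{Proof of \eqref{mono-eq}.}

Take $\tau=0$. Then $Q=0$ and $e=E+2A$, and the integral in \eqref{master} is at most $CF$. Since $rW'=\kappa W$,
\begin{align*}
r(WE)'&=W(rE'+\kappa E)\geq2W(1-\kappa)A-CrF\geq-CrF,\\
(rE)'&\geq E+2A-\kappa e-CrF\geq\tfrac12e-CrF .
\end{align*}

\divider{Proof of the uniqueness statement.}

Suppose that $f=0$ and $E\leq0$ on $(\rho,\infty)$. For every $\tau\geq0$, \eqref{master} gives
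$$rE_\tau'+(2-\kappa)E_\tau\geq2(1-\kappa)(P+B)\geq0.$$
In other words, $r^2W^{-1}E_\tau$ is non-decreasing. With $v_0:=r^\nu u$ we also have
\begin{equation}\label{expand}
e^{-2\phi}E_\tau=E+2\phi'\Re\int av_0X\bar v_0\,d\sigma_r+2(\phi')^2\int a|v_0|^2\,d\sigma_r .
\end{equation}
Assume that $u$ does not vanish identically on some level set $\{r=r_0\}$ with $r_0>\rho$. By \eqref{expand} we can fix $\tau$ so large that $E_\tau(r_0)>0$. From now on constants may depend on $\tau$, $\lambda$ and $u$.

By monotonicity, $E_\tau\geq cr^{-2}$ for $r\geq r_0$. The last two terms of \eqref{expand} are $O(e(r)/r)$, and $e^{2\phi}\leq Cr^{4\tau}$. We deduce that
\begin{equation}\label{two}
e(r)\geq cr^{-2-4\tau},\qquad-rE(r)\leq Ce(r)\qquad\text{for }r\geq r_0 .
\end{equation}
On the other hand, the inequalities $(rE)'\geq\frac12e$ and $E\leq0$ show that $I(r):=\int_r^\infty e(s)\,ds$ is finite and at most $-2rE(r)$. The second bound in \eqref{two} then gives $I\leq-CI'$, so $I$ decays exponentially. This contradicts the first bound in \eqref{two}, and Proposition \ref{mono} is proved.

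\section{A Lipschitz counterexample}\label{lip-sec}

We now prove Theorem \ref{lip}. Write points of $\R^n$ as $(s\cos\theta,s\sin\theta,z,y)$, with $z\in\R$ and $y\in\R^{n-3}$. When $n=3$, the variable $y$ and all cutoffs in $y$ should be omitted. The metric will be
\begin{equation}\label{metric}
g=e^{2q}\,ds^2+b^2\,d\theta^2+dz^2+|dy|^2 ,
\end{equation}
where $b=b(s,z,y)$ is smooth and $q$ is rough.

Put $b_0(z):=10-|z|/10$. Let $\chi(z,y)$ be smooth and compactly supported in $\{\frac12<|z|<6\}$, with $0\leq\chi\leq1$, and equal to $1$ exactly on $\{1\leq|z|\leq5,\ |y|\leq1\}$. Let $\chi_0(t)$ be smooth, even, non-increasing in $|t|$, supported in $[-2,2]$, and equal to $1$ exactly on $[-1,1]$. Define
$$b:=s-\chi(z,y)\,(s-b_0(z))\,\chi_0(s-b_0(z)).$$
Then $b>0$ for $s>0$, and $b=s$ outside a compact subset of $\{s>7\}$. We have $(t\chi_0(t))'\leq1$, with equality only for $|t|\leq1$. So $\partial_sb\geq0$, with equality exactly on
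$$\Omega:=\{1\leq|z|\leq5,\ |y|\leq1,\ |s-b_0(z)|\leq1\}.$$
On $\Omega$ we have $b=b_0$, $\partial_zb=b_0'$ and $\partial_yb=0$. Note that $\Omega$ contains $\{9\leq s\leq10,\ 1\leq|z|\leq5,\ |y|\leq1\}$.

\divider{Step 1: There is no trapping.}

\begin{lemma}\label{escape}
Let $q$ be any everywhere differentiable function with bounded derivative and compact support in $\{9\leq s\leq10\}$. Then the metric \eqref{metric} has property {\rm (i)} of Theorem \ref{lip}.
\end{lemma}

\begin{proof}
We have $2p=e^{-2q}\xi_s^2+b^{-2}\xi_\theta^2+\xi_z^2+|\xi_y|^2$. The functions $s\xi_s=x_1\xi_1+x_2\xi_2$ and $\xi_\theta=x_1\xi_2-x_2\xi_1$ are smooth on $T^*\R^n$. We work on the compact set $\Sigma$ of unit covectors over $\overline B$. Put
$$G_1:=e^{-2q}\xi_s^2+s\,\partial_sb\,\frac{\xi_\theta^2}{b^3}\geq0 .$$
Near the axis $G_1=\xi_1^2+\xi_2^2$, so $G_1$ is continuous. Let $a_1:=e^{\Lambda s^2}s\xi_s$ with $\Lambda:=\sup|\partial_sq|$. Then
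$$\{p,a_1\}=e^{\Lambda s^2}\Big((1+2\Lambda s^2+s\,\partial_sq)e^{-2q}\xi_s^2+s\,\partial_sb\,\frac{\xi_\theta^2}{b^3}\Big)\geq G_1 .$$
Let $S(z)$ be smooth and equal to the sign of $z$ for $|z|\geq\frac12$, and put $a_2:=(z-S(z)\xi_\theta^2)\xi_z+y\cdot\xi_y$. Every term of $\partial_xp$ containing a derivative of $q$ carries a factor $\xi_s^2$. Hence $\{p,a_2\}=G_2+O(G_1)$ on $\Sigma$, where $G_2$ is the continuous function
$$G_2:=(1-S'\xi_\theta^2)\xi_z^2+|\xi_y|^2+\big((z-S\xi_\theta^2)\partial_zb+y\cdot\partial_yb\big)\frac{\xi_\theta^2}{b^3}.$$

Consider a point of $\Sigma$ where $G_1=0$. If $\xi_1=\xi_2=0$ there, then $G_2=1$. Otherwise $\xi_s=0$ and the point lies over $\Omega$. Writing $t:=\xi_\theta^2/b_0^2\in[0,1]$, we then have
$$G_2=1-t+\frac{t\,(b_0^2t-|z|)}{10\,b_0}.$$
Since $b_0\geq9$ and $|z|\leq5$, this is positive, as one sees by treating $t\leq\frac12$ and $t\geq\frac12$ separately. Thus $G_2>0$ wherever $G_1=0$. By compactness, $\{p,\Lambda'a_1+a_2\}\geq c>0$ on $\Sigma$ when $\Lambda'$ is large. We take $a:=(\Lambda'a_1+a_2)/c$.
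\end{proof}

\divider{Step 2: The gratings.}

Let $\mathcal D:=\partial_z^2+b_0^{-2}\partial_\theta^2$ on the cylinder $\R\times(\R/2\pi\Z)$.

\begin{lemma}\label{grating}
Let $m$ be a large integer and $\lambda:=m/b_0(4)$. There are real smooth functions $q$ and $w\neq0$ of $(z,\theta)$ such that $q$ is supported in $\{2\leq|z|\leq3\}$, $w$ is supported in $\{|z|\leq5\}$, $w$ is independent of $\theta$ for $|z|\leq2$, and
$$\lambda|q|+|\partial q|\leq C,\qquad\big\|\big(\mathcal D+\lambda^2-\tfrac12(\mathcal Dq)\big)w\big\|_{L^2}\leq C\|w\|_{L^2},$$
with $C$ independent of $m$.
\end{lemma}

The wave $w$ has angular momentum $0$ for $|z|\leq2$. The gratings convert it to angular momentum $\pm m$, and it is then reflected at the turning points $|z|=4$.

\begin{proof}
We work on $z\geq0$ and extend evenly. Let $\psi\neq0$ be a real solution of
$$\psi''+(\lambda^2-m^2/b_0^2)\psi=0\quad\text{on }[1,5],\qquad\psi(5)=0 .$$
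Near $[2,3]$ define $k(z)\in(0,1)$ by $m^2/b_0^2=\lambda^2(1-k^2)$; this function does not depend on $m$. By the Liouville--Green approximation \cite[Chapter 6]{olver} we can normalize $\psi$ so that on $[2,3]$
\begin{equation}\label{wkb}
\psi=k^{-1/2}\cos\Phi+O(1/\lambda),\qquad\psi'=-\lambda k^{1/2}\sin\Phi+O(1),
\end{equation}
where $\Phi$ is a suitable primitive of $\lambda k$. On $[4,5]$ we have $\lambda^2\leq m^2/b_0^2$. Take a smooth $\eta$ with $\eta(4)=0$ and $\eta=1$ on $[\frac92,5]$. Testing the equation against $\eta^2\psi$ gives $\int_4^5|(\eta\psi)'|^2\leq\int_4^5|\eta'\psi|^2$, and so
\begin{equation}\label{tail}
\|\psi\|_{H^1(9/2,5)}\leq C\|\psi\|_{L^2(4,9/2)} .
\end{equation}

Fix a smooth $\gamma(z)$ equal to $0$ for $z\leq2$ and to $\pi/2$ for $z\geq3$. Fix a smooth $\zeta(z)$ equal to $1$ for $z\leq\frac92$ and to $0$ for $z\geq\frac{19}4$. Define
\begin{align*}
w_0&:=\cos\gamma\,\cos\lambda z+\sqrt2\,\zeta\psi\,\sin\gamma\,\cos m\theta,\\
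V&:=4\sqrt2\,\lambda\gamma'k^{1/2}\sin(\lambda z-\Phi)\cos m\theta .
\end{align*}
For $z\leq2$ and for $3\leq z\leq\frac92$ we have $(\mathcal D+\lambda^2-V)w_0=0$. On $z\geq\frac92$, this function has $L^2$ norm at most $C\|\psi\|_{L^2(4,9/2)}$ by \eqref{tail}. For $2\leq z\leq3$, \eqref{wkb} gives
\begin{align*}
(\mathcal D+\lambda^2)w_0={}&2\lambda\gamma'\sin\gamma\,\sin\lambda z-2\sqrt2\,\lambda\gamma'k^{1/2}\cos\gamma\,\sin\Phi\,\cos m\theta+O(1),\\
Vw_0={}&2\lambda\gamma'\sin\gamma\,\big(\sin\lambda z+\sin(\lambda z-2\Phi)\big)(1+\cos2m\theta)\\
&+2\sqrt2\,\lambda\gamma'k^{1/2}\cos\gamma\,\big(\sin(2\lambda z-\Phi)-\sin\Phi\big)\cos m\theta+O(1).
\end{align*}
Both main terms of the first expression occur in the second. Hence, on this interval,
$$(\mathcal D+\lambda^2-V)w_0=-\lambda\sum_{i=1}^4d_i(z)\sin\Psi_i\,\cos(l_im\theta)+O(1),$$
where the $d_i$ are fixed smooth functions supported in $[2,3]$. The phases $\Psi_i$, the integers $l_i$, and the functions $\varpi_i:=1-(\Psi_i'/\lambda)^2-l_i^2(1-k^2)$ are
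$$\begin{array}{c|cccc}
\Psi_i&2\lambda z-\Phi&\lambda z-2\Phi&\lambda z&\lambda z-2\Phi\\
l_i&1&0&2&2\\
\varpi_i&-4(1-k)&4k(1-k)&-4(1-k^2)&-4(1-k)
\end{array}$$
None of the $\varpi_i$ vanishes, because $0<k<1$. So we may set
$$w_1:=\lambda^{-1}\sum_{i=1}^4\frac{d_i}{\varpi_i}\sin\Psi_i\,\cos(l_im\theta),\qquad w:=w_0+w_1 .$$
Then $(\mathcal D+\lambda^2)w_1=\lambda\sum_id_i\sin\Psi_i\cos(l_im\theta)+O(1)$ and $Vw_1=O(1)$. Consequently
$$\|(\mathcal D+\lambda^2-V)w\|_{L^2}\leq C+C\|\psi\|_{L^2(4,9/2)}\leq C\|w\|_{L^2}.$$
In the last step we used that $w=\cos\lambda z$ on $[0,2]$ and $w=\sqrt2\,\psi\cos m\theta$ on $[4,\frac92]$.

Finally put $q:=-\lambda^{-2}V/(1-k)$. Then $\lambda|q|+|\partial q|\leq C$. Since $(1-k)^2+(1-k^2)=2(1-k)$, we have $\frac12\mathcal Dq=V+O(1)$, and the lemma follows.
\end{proof}

\divider{Step 3: Stacking the gratings.}

For all large $j$, let $\lambda_j,q_j,w_j$ be given by Lemma \ref{grating} with $m=2^{j^2}$. Choose $\tilde\alpha,\alpha\in C_c^\infty((1,2))$ and $\tilde\beta,\beta\in C_c^\infty(\{|y|<1\})$, with $\alpha$ and $\beta$ non-zero, $\tilde\alpha=1$ near $\supp\alpha$, and $\tilde\beta=1$ near $\supp\beta$. Define
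$$q:=\sum_j\tilde\alpha(2^j(s-9))\,\tilde\beta(y)\,q_j(z,\theta).$$
The terms have disjoint supports, and $2^j/\lambda_j\to0$. So $q$ is smooth off $\{s=9\}$ with bounded derivative, and $q=o(|s-9|)$ as $s\to9$. Thus $q$ is everywhere differentiable, and Lemma \ref{escape} gives (i).

Let $J:=e^qb$ be the volume density in the coordinates $(s,\theta,z,y)$, and put
$$U_j:=\alpha(2^j(s-9))\,\beta(y)\,w_j(z,\theta),\qquad u_j:=J^{-1/2}U_j\in C_c^\infty(\R^n).$$
With $\ell:=\frac12\log J$, we have in these coordinates
$$J^{1/2}\Delta_gu_j=\sum_i\partial_i(g^{ii}\partial_iU_j)-\Big(\sum_i\partial_i(g^{ii}\partial_i\ell)+g^{ii}(\partial_i\ell)^2\Big)U_j .$$
Near $\supp U_j$ we have $q=q_j(z,\theta)$. On $\supp U_j$ we also have $b=b_0$ wherever $|z|\geq1$. Where $|z|\leq1$, the function $q_j$ vanishes and $w_j$ does not depend on $\theta$. So the expression in the large parentheses is $\frac12\mathcal Dq_j+O(1)$, and the first sum is $\mathcal DU_j+e^{-2q}\partial_s^2U_j+\Delta_yU_j$. Lemma \ref{grating} now gives
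$$\|(H-\lambda_j^2)u_j\|\leq C4^j\|u_j\| .$$
Let $K$ be a closed ball containing the supports of all the $u_j$ and of the perturbation. By Lemma \ref{quasi}, the quantity in (ii) is at least $c\,4^{-j}\lambda_j^{2\delta}$. This tends to infinity because $\lambda_j\geq c2^{j^2}$. Theorem \ref{lip} is proved.

\section{A slowly decaying counterexample}

Finally we prove Theorem \ref{slow}. In this section $r=|x|$. Let $\kappa>0$ be small. Let $\psi\in C_c^\infty((0,1))$ satisfy $0\leq\psi\leq2$ and $\int\psi=1$. Let $\chi$ be smooth and non-decreasing, equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$. Put
$$b(r):=\kappa\chi(r)\int_0^1\psi(s)\,\frac{\eps(r+s)}{r+s}\,ds .$$
Then $b$ is smooth, $b'$ is bounded, and $\int b=\infty$. The integral in this formula is a non-increasing function of $r$, so
\begin{equation}\label{bv}
b(r)+\int_r^\infty|b'|\leq3\kappa\eps(r)/r\qquad\text{for }r\geq2 .
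\end{equation}

On $[0,1]$ let $u(r)$ be the smooth radial solution of the Euclidean equation $\Delta u+u=0$ with $u(0)=1$, and let $\beta:=(n-1)/r$. Write $u=A\cos\vartheta$ and $u'=-A\sin\vartheta$ at $r=1$, with $A>0$. For a parameter $|t|\leq\frac14$, continue $A$ and $\vartheta$ to $r\geq1$ by solving
$$\vartheta'=1-\beta\sin\vartheta\cos\vartheta,\qquad A'=-\beta A\sin^2\vartheta,\qquad\beta:=\frac{n-1}r+t\psi(r-1)-b\cos2\vartheta .$$
Then $u:=A\cos\vartheta$ satisfies $u'=-A\sin\vartheta$ and $u''+\beta u'+u=0$. For small $\kappa$ we have $0<\beta\leq C/r$. Hence $\cos l\vartheta=(\sin l\vartheta)'/l+O(1/r)$ for $l=2,4$. Integrating by parts and using \eqref{bv}, we see that $\int^\infty r^{-1}\cos2\vartheta\,dr$ converges. In the same way $\int^\infty b\cos l\vartheta\,dr$ converges, with
\begin{equation}\label{osc}
\Big|\int_r^\infty b\cos l\vartheta\Big|\leq C\kappa\eps(r)/r\qquad(r\geq2,\ l=2,4)
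\end{equation}
uniformly in $t$. In particular $\int_2^\infty b\cos2\vartheta$ is continuous in $t$ and is $O(\kappa)$. By the intermediate value theorem we can fix $t$ so that it equals this integral.

Let $q(r):=\int_0^r(\beta(s)-(n-1)/s)\,ds$ and $J:=r^{n-1}e^q$, and define
$$g:=dr^2+J^{2/(n-1)}g_{S^{n-1}} .$$
This metric is smooth, and is Euclidean for $r\leq1$. By the choice of $t$, $q(r)=\int_r^\infty b\cos2\vartheta$ for $r\geq2$. So $|q|+r|q'|\leq C\kappa\eps(r)$ there, and \eqref{decay} holds for small $\kappa$. The function $\int_0^rJ^{1/(n-1)}$ has Hessian $(J^{1/(n-1)})'g$, which is positive definite because $\beta>0$. Hence $g$ is non-trapping.

Since $J'/J=\beta$, the function $u$ solves $\Delta_gu+u=0$. For $r\geq2$,
$$(\log(JA^2))'=\beta\cos2\vartheta=\frac{n-1}r\cos2\vartheta-\frac b2\cos4\vartheta-\frac b2 .$$
The first two terms have convergent integrals, while $\int b=\infty$. Therefore $JA^2\to0$ as $r\to\infty$.

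For large $R$ let $u_R:=(1-\chi(r/R))u$ and $f_R:=(H-1)u_R$. The function $f_R$ is supported in $\{2R\leq r\leq3R\}$. Since $\beta$ and $\beta'$ are bounded there, $|f_R|+|f_R'|\leq CA/R$. From $JA^2\to0$ we obtain
$$\|u_R\|_{H^1}^2=o(R),\qquad\|f_R\|_{H^1}^2=o(1/R).$$
Let $G(s)$ be the restriction of $\nabla e^{-is(H-1)}u_R$ to the unit ball. Then $G'(s)$ is the restriction of $-i\nabla e^{-is(H-1)}f_R$. If \eqref{weak} held, we would have
$$\|G(0)\|_{L^2_x}^2\leq2\|G\|_{L^2_{s,x}}\|G'\|_{L^2_{s,x}}\leq C\|u_R\|_{H^1}\|f_R\|_{H^1}\to0\qquad\text{as }R\to\infty.$$
But $G(0)$ is the restriction of $\nabla u$ to the unit ball, which is non-zero and independent of $R$. This contradiction proves Theorem \ref{slow}.

\begin{thebibliography}{99}

\bibitem{agmon} S. Agmon, \emph{Lower bounds for solutions of Schr\"odinger equations}, J. Analyse Math. \textbf{23} (1970), 1--25.

\bibitem{br} J.-M. Bouclet, J. Royer, \emph{Sharp low frequency resolvent estimates on asymptotically conical manifolds}, arXiv:1401.4316.

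\bibitem{burq} N. Burq, \emph{Semi-classical estimates for the resolvent in nontrapping geometries}, Int. Math. Res. Not. (2002), no. 5, 221--241.

\bibitem{bdl} N. Burq, B. Dehman, J. Le Rousseau, \emph{Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold}, arXiv:2306.01023.

\bibitem{cv} F. Cardoso, G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds. II}, Ann. Henri Poincar\'e \textbf{3} (2002), 673--691.

\bibitem{cz} C. Castro, E. Zuazua, \emph{Concentration and lack of observability of waves in highly heterogeneous media}, Arch. Ration. Mech. Anal. \textbf{164} (2002), 39--72.

\bibitem{constantin} P. Constantin, J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. \textbf{1} (1988), 413--439.

\bibitem{cks} W. Craig, T. Kappeler, W. Strauss, \emph{Microlocal dispersive smoothing for the Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{48} (1995), 769--860.

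\bibitem{davies} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{doi} S. Doi, \emph{Smoothing effects of Schr\"odinger evolution groups on Riemannian manifolds}, Duke Math. J. \textbf{82} (1996), 679--706.

\bibitem{gsw} J. Galkowski, E. A. Spence, J. Wunsch, \emph{Optimal constants in nontrapping resolvent estimates and applications in numerical analysis}, arXiv:1810.13426.

\bibitem{hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{jl} S. Jitomirskaya, W. Liu, \emph{Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian}, arXiv:1805.01072.

\bibitem{kato59} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. \textbf{12} (1959), 403--425.

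\bibitem{kato66} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{mmt} J. Marzuola, J. Metcalfe, D. Tataru, \emph{Strichartz estimates and local smoothing estimates for asymptotically flat Schr\"odinger equations}, J. Funct. Anal. \textbf{255} (2008), 1497--1553; arXiv:0706.0544.

\bibitem{vnw} J. von Neumann, E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. \textbf{30} (1929), 465--467.

\bibitem{olver} F. W. J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

\bibitem{rt} I. Rodnianski, T. Tao, \emph{Long-time decay estimates for the Schr\"odinger equation on manifolds}, in: Mathematical aspects of nonlinear dispersive equations, Ann. of Math. Stud. \textbf{163}, Princeton University Press, 2007, 223--253.

\bibitem{rt2} I. Rodnianski, T. Tao, \emph{Effective limiting absorption principles, and applications}, Comm. Math. Phys. \textbf{333} (2015), 1--95; arXiv:1105.0873.

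\bibitem{sjolin} P. Sj\"olin, \emph{Regularity of solutions to the Schr\"odinger equation}, Duke Math. J. \textbf{55} (1987), 699--715.

\bibitem{vega} L. Vega, \emph{Schr\"odinger equations: pointwise convergence to the initial data}, Proc. Amer. Math. Soc. \textbf{102} (1988), 874--878.

\bibitem{yariv} A. Yariv, \emph{Coupled-mode theory for guided-wave optics}, IEEE J. Quantum Electron. \textbf{9} (1973), 919--933.

\bibitem{zworski} M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics \textbf{138}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
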